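\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\FL}{\mathrm{FL}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\sP}{{}^*\!P}

\title[]{Filling length of loops\\under a lower Ricci curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
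Let $M$ be a closed $n$-manifold with $\Ric\ge-(n-1)$ and diameter $d\le D$. We show that a contractible loop of length $l\le D$ can be contracted through based loops of length at most $C(n,D)\max\{l,d\}$. No lower volume bound is assumed. Consequently, if $M$ is simply connected, the constant in Gromov's theorem on the loop space of $M$ is at most $C(n,D)d$.
\end{abstract}

\maketitle

\section*{Introduction}

Quantitative Morse theory on loop spaces depends on knowing how long a loop must become while it is contracted. Gromov proved that on a closed simply connected Riemannian manifold, every homology class of degree $m\ge1$ of the loop space is represented by loops of length at most $Cm$, where $C$ depends on the metric \cite{Gr1}. Nabutovsky and Rotman bounded $C$ by the diameter and the length needed to contract short loops \cite{NR2}. By examples of Frankel and Katz \cite{FK}, the diameter alone does not control the latter quantity.

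It is therefore natural to ask which curvature bounds do control it. The estimates in \cite{Ro1,NR1,BCRS} use lower bounds on sectional curvature and on volume. Wu and Zhu obtained a bound for simply connected $4$-manifolds with $|\Ric|\le3$, bounded diameter, and a lower volume bound \cite{WZ}. When $\Ric\ge n-1$, index estimates give bounds in terms of the Myers bound $\pi$ rather than the actual diameter \cite{Ro2,Ra}. These works leave open whether a lower Ricci curvature bound and the diameter suffice. To our knowledge, this was unknown for collapsing manifolds even under nonnegative sectional curvature.

We settle this problem in all dimensions and for all fundamental groups.

\begin{thmA}
Given $n$ and $D$, there is a constant $C(n,D)$ with the following property. Let $M$ be a closed Riemannian $n$-manifold with
$$\Ric\ge-(n-1),\qquad \diam(M)\le D.$$
Then every contractible loop of length $l\le D$ can be contracted, with its base point fixed, through loops of length at most $C(n,D)\max\{l,\diam(M)\}$.
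\end{thmA}

By scaling, when $\Ric\ge0$ the conclusion holds for all contractible loops, with a constant depending only on $n$.

Theorem A comes from a local estimate, which we state using Gromov's filling length \cite{Gr2}.

\begin{defn}
An \textit{$L$-homotopy} is a homotopy with fixed end points through paths of length at most $L$. The \textit{filling length} of a loop $c$ is
$$\FL(c)=\inf\{L\mid c\text{ is $L$-homotopic to a constant loop}\}.$$
\end{defn}

\begin{thm}\label{local}
Given $n$ and $R$, there is a constant $C(n,R)$ with the following property. Let $M$ be a complete $n$-manifold with $\Ric\ge-(n-1)$, and let $r\le R$. If a loop $c$ at $x$ has length at most $r$ and is contractible in $B_r(x)$, then $\FL(c)\le C(n,R)r$.
\end{thm}

Thus the filling length is bounded linearly by the module of $1$-contractibility studied by Pan and Wei \cite{PW}. As an application, we obtain a uniform version of Gromov's theorem.

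\begin{thmB}
Let $M$ be a closed simply connected $n$-manifold with $\Ric\ge-(n-1)$ and diameter $d\le D$. Let $\Omega$ be the space of paths between two given points of $M$, or the free loop space. Then every map from a finite $m$-dimensional complex to $\Omega$ is homotopic to a map into the curves of length at most $C(n,D)(m+1)d$.
\end{thmB}

The closest earlier statement is \cite[Theorem 1.1]{BCRS}. It assumes a lower sectional curvature bound, and its estimate also depends on a lower volume bound and on a bound for the contraction of short loops. Theorem B needs none of these. On the other hand, our constants come from a compactness argument and are not explicit. Section \ref{sec_loop} also contains bounds for the width of homotopies and for the topological entropy.

The difficulty is collapse. Small balls need not be simply connected, and the local fundamental groups are not of bounded order. Killing one short loop may kill its conjugates, then their conjugates, and so on, with each round costing more length. Nor can one pass through an area estimate, since the filling area is unbounded even for $\sec\ge0$ (Remark \ref{area}).

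Our strategy is the one Pan and Wei used to prove semi-local simple connectedness of non-collapsing Ricci limit spaces \cite{PW}. Small loops become deck transformations of local covers, and a homotopy is built by successive refinements with summable errors. In \cite{PW}, the process of passing to covers stops because each cover doubles the volume. This is not available under collapse. Wang dealt with that case for the qualitative problem by using limit Lie groups \cite{Wa}, and we use these groups as well. To control length, we replace volume doubling with two algebraic facts.

More precisely, we first reduce to a problem at one scale, where loops that are contractible at half that scale may be inserted or deleted at will. A contradicting sequence then defines a group $G$ of bounded loops modulo bounded deformations. Local covers show that the small loops of $G$ are controlled by a finitely generated virtually nilpotent subgroup (Proposition \ref{structure}). The first algebraic fact is that products in a nilpotent group can be rearranged so that all partial products stay bounded (Lemma \ref{steinitz}). The second is that, by Hilbert's basis theorem, boundedly many rounds of consequences generate all relations among small loops (Lemma \ref{noether}).

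\tableofcontents

\section{Reduction to a single scale}\label{sec_red}

Manifolds are complete, connected, and of dimension $n\ge2$. Paths are rectifiable unless we say otherwise. We write $|\alpha|$ for the length of $\alpha$, $\bar\alpha$ for its reverse, and $\alpha\beta$ for $\alpha$ followed by $\beta$.

\begin{defn}
A loop $e$ at $y$ is \textit{$r$-local} if $|e|\le r$ and $e$ is contractible in $B_r(y)$. An \textit{$r$-move} replaces a path $\alpha\beta$ by $\alpha e\beta$, or conversely, where $e$ is $r$-local. Two paths are \textit{$(r,L)$-equivalent} if they are related by finitely many $L$-homotopies and $r$-moves, with all paths involved of length at most $L$.
\end{defn}

\begin{thm}\label{one_scale}
Given $n$ and $\kappa>0$, there is $L$ such that on any $n$-manifold with $\Ric\ge-(n-1)\kappa$, every $2$-local loop is $(1,L)$-equivalent to a constant loop.
\end{thm}

\begin{proof}[Proof of Theorems \ref{local} and A, assuming Theorem \ref{one_scale}]
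Take $\kappa=R^2$. By scaling, for $s\le R$ every $s$-local loop is $(s/2,Ls/2)$-equivalent to a constant loop. Let $F_j$ be the supremum of $\FL$ over all $2^{-j}r$-local loops based within distance $Lr(1-2^{-j})$ of $x$. A move $\alpha e\beta\to\alpha\beta$ can be realized by contracting $e$ while $\alpha$ and $\beta$ stay fixed. The moves are performed one at a time, so
$$F_j\le 2^{-j-1}Lr+F_{j+1}.$$
All base points lie in one compact set, on which short loops can be contracted radially. Hence $F_j\to0$ and $F_0\le Lr$. Theorem A is the case $r=2\max\{l,\diam(M)\}$.
\end{proof}

From now until the end of Section \ref{sec_proof}, we suppose that Theorem \ref{one_scale} fails. Then there are $(M_i,x_i)$ with $\Ric\ge-(n-1)\kappa$ and $2$-local loops $c_i$ at $x_i$ such that $c_i$ is not $(1,i)$-equivalent to a constant loop. Fix a non-principal ultrafilter $\omega$. All limits are taken along $\omega$, and statements about sequences are meant for $\omega$-almost every $i$. Let $(X,x)$ be the pointed Gromov-Hausdorff limit of $(M_i,x_i)$.

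We use the language of ultraproducts, as in \cite{BGT}. An \textit{internal set} consists of all sequences $(a_i)$ with $a_i\in A_i$, for given sets $A_i$. Internal maps, groups, and subgroups are likewise defined index by index. An \textit{internal sequence} $(g_k)_{0\le k\le\nu}$ is given by a finite sequence for each $i$, whose length $\nu_i$ may be unbounded. The ultrapower of $A$ is ${}^*\!A$. The word ``finite'' keeps its ordinary meaning. We often use \textit{saturation}: an internal set covered by an increasing sequence of internal sets is contained in one of them. (Otherwise choose, for each $i$, a point outside as many of the first $i$ sets as possible.)

A \textit{point} is a sequence $z=(z_i)$ with $d(z_i,x_i)$ bounded; it \textit{lies over} its limit in $X$. A \textit{path} between points is a sequence of paths of bounded length. Two paths are \textit{equivalent} if they are $(1,L)$-equivalent for some $L$ independent of $i$. The equivalence classes form a groupoid. Let $G_z$ be its group of loops at $z$. We will reach a contradiction by showing that $c=(c_i)$ is trivial in $G_{(x_i)}$.

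\begin{rem}\label{short}
If $|\alpha|+|\beta|\le1$ and $\alpha,\beta$ are homotopic inside an open ball of radius $1/2$, then they are $(1,2)$-equivalent. Indeed, insert the $1$-local loop $\bar\alpha\beta$ after $\alpha$ and cancel $\alpha\bar\alpha$.
\end{rem}

Let $G=G_z$ and let $\Pi$ be an internal group, possibly trivial. Elements of $\Pi\times G$ are represented by pairs consisting of an element of $\Pi$ and a loop.

\begin{defn}
A \textit{chain} in $\Pi\times G$ is an internal sequence $(g_k)_{0\le k\le\nu}$ of such pairs in which the loops have uniformly bounded length. Its \textit{steps} are the elements $g_k^{-1}g_{k+1}$. A subgroup $H$ is \textit{closed} if every chain that starts at $1$ and has all steps in $H$ ends in $H$. We write $\cl(E)$ for the smallest closed subgroup containing $E$.
\end{defn}

Conjugation preserves closed subgroups. Hence an element that normalizes $H$ also normalizes $\cl(H)$.

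\begin{lem}\label{chains}
(1) The trivial subgroup is closed.\\
(2) If $E$ is finite, then $\cl(E)$ is the set of ends of chains that start at $1$ and have steps in $E\cup E^{-1}\cup\{1\}$. The representatives of its elements form an increasing union of a sequence of internal sets.
\end{lem}

\begin{proof}
(1) By saturation, there is one $L$ such that any two consecutive loops of the chain are $(1,L)$-equivalent. Perform these deformations one after another; the bound $L$ does not accumulate.

(2) Concatenating and reversing chains shows that the set of ends is a subgroup, and it lies in $\cl(E)$. Fix representatives of $E\cup E^{-1}\cup\{1\}$. Let $E_L$ be the internal set of ends of chains from $1$ whose loops have length at most $L$ and whose steps are $(1,L)$-equivalent to these representatives. Suppose that a chain $(g_k)$ from $1$ has all steps in $\bigcup_LE_L$. By saturation they lie in one $E_L$. Choose internally a chain for each step, multiply it on the left by $g_k$, and concatenate. The lengths remain bounded, so $g_\nu\in\bigcup_LE_L$.
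\end{proof}

\section{Small loops and local covers}\label{sec_cover}

This section contains all the geometry in the proof. Its goal is the following statement.

\begin{prop}\label{structure}
There are a point $q$ with $d(q_i,x_i)<1$ and a finitely generated virtually nilpotent subgroup $\Lambda$ of $G_q$ such that $\cl(\Lambda)$ is normal in $G_q$, and for each $L$ the loops of length at most $L$ lie in finitely many cosets of $\cl(\Lambda)$.
\end{prop}

Say that $z\in M$ is \textit{$(k,\delta)$-split at scale $r$} if $\Ric\ge-\delta r^{-2}$ and, after rescaling by $r^{-1}$, the ball $B_{1/\delta}(z)$ is $\delta$-close in the pointed Gromov-Hausdorff sense to a ball in some product $\R^k\times Z$ of length spaces. A point of a Ricci limit space is \textit{regular} if, for some $k\ge0$, all its tangent cones are $\R^k$. We use the following known results.

\begin{thm}\label{known}
(1) \cite{CC2} In a limit of $n$-manifolds with a uniform lower Ricci bound, regular points are dense, and they have $k\le n$.\\
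(2) (\cite{CC1}; see also \cite[Section 2]{KW}) For $\epsilon>0$ there is $\delta(n,\epsilon)>0$ such that if $z$ is $(k,\delta)$-split at scale $1$, then some point of $B_1(z)$ is $(k,\epsilon)$-split at every scale $r\le1$.\\
(3) \cite[Theorem 1]{KW} If $\Ric>-(n-1)$ on $B_1(z)$, the image of $\pi_1(B_{\epsilon(n)}(z))$ in $\pi_1(B_1(z))$ has a nilpotent subgroup of index at most $C(n)$ and step at most $n$.\\
(4) An $\mathrm{RCD}(K,N)$ space with $N<\infty$ has non-branching geodesics \cite{De}, and its isometry group is a Lie group \cite{GS,Sos}.
\end{thm}

Item (2) is the standard maximal function estimate for harmonic splitting maps. To apply (4) to local covers, we make them complete by a conformal change, as in \cite{St}.

\begin{lem}\label{complete}
Suppose that $\Ric\ge-(n-1)\kappa$ and $w\in M$. There is a connected open set $U(w)$, with $B_{1/4}(w)\subset U(w)\subset B_{1/2}(w)$, that carries a complete weighted metric with Bakry-\'Emery curvature $\Ric_{n+1}\ge-K(n,\kappa)$. This metric agrees with the original one on $B_{1/4}(w)$.
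\end{lem}

\begin{proof}
By \cite[Theorem 6.33]{CC1}, there is a cut-off function $\phi$ supported in $B_{1/2}(w)$, equal to $1$ on $B_{1/4}(w)$, with $|\nabla\phi|+|\Delta\phi|\le C(n,\kappa)$. Let $U(w)$ be the component of $\{\phi>0\}$ containing $w$. Give it the metric $\phi^{-2}g$ and the measure $\phi^{-2}\mathrm{vol}_g$. The metric is complete because $\phi$ is Lipschitz and vanishes on $\partial U(w)$. With $f=-\log\phi$, the conformal change formulas give
$$\Ric_{n+1}=\Ric_g-(\Delta f)g-(n-1)(n-2)\,df\otimes df.$$
The functions $\phi^2\Delta f=|\nabla\phi|^2-\phi\Delta\phi$ and $\phi^2|\nabla f|^2=|\nabla\phi|^2$ are bounded, which gives the estimate.
\end{proof}

Let $(\widetilde U(w),\tilde w)$ be the universal cover of $U(w)$ with the lifted weighted metric, and let $\Gamma(w)$ be its deck group. Put $|g|=d(g\tilde w,\tilde w)$ for $g\in\Gamma(w)$. The metric on $B_{1/4}(\tilde w)$ is the lift of the original one. By Remark \ref{short}, relations among short loops in $\Gamma(w)$ hold in our groupoid.

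The next lemma is Sormani's uniform cut argument \cite{Sor}, in a local form like that of \cite[Section 5]{PW}. By the Abresch-Gromoll estimate \cite{AG}, we can fix $s=s(n)\in(0,1/10)$ with the following property. Suppose that a minimal geodesic has length in $[r/2,r]$, and that $\Ric\ge-(n-1)r^{-2}$ within distance $10r$ of it. Then points within $sr$ of its midpoint have excess less than $sr/2$. Put $\theta=1-s/4$, and fix $r_0\le s/100$ with $\kappa r_0^2\le1$.

\begin{defn}
A scale $r$ is \textit{good} for $q\in M$ if for each $m$ with $r/4\le d(q,m)\le r$ there is $y$ with $d(m,y)\le sr$ and $d(q,y)\ge d(q,m)+sr/2$. Otherwise it is \textit{bad}.
\end{defn}

\begin{lem}\label{cut}
If $r\le r_0$ is good for $q$, then each $g\in\Gamma(q)$ with $|g|\le r$ is a product $g'g''$ with $|g'|,|g''|\le\theta r$.
\end{lem}

\begin{proof}
We may assume $|g|>\theta r$. Let $\tilde m$ be the midpoint of a minimal geodesic from $\tilde q$ to $g\tilde q$, and let $m$ be its projection. If $d(q,m)\le(1/2-s/4)r$, take $g'$ with $d(g'\tilde q,\tilde m)=d(q,m)$, and we are done. Otherwise choose $y$ as in the definition, and lift it to a point within $sr$ of $\tilde m$. This lift is farther than $(1/2+s/4)r$ from both $\tilde q$ and $g\tilde q$. Its excess is more than $sr/2$, a contradiction.
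\end{proof}

Say that $z$ is \textit{$k$-Euclidean at scale $r$} if $B_{2r}(z)$ is pointed $\eta r$-close to the ball of radius $2r$ in $\R^k$. We fix $\eta=\eta(n)>0$ so small that $r$ is then good for every point within $\eta r$ of $z$. The next two lemmas adapt the bound on short generators in \cite[Section 2]{KW} (see also \cite{Xu}). We need, in addition, control of partial products.

\begin{lem}\label{bad}
If $\Ric\ge-(n-1)$ and $z\in M$, there is $q\in B_1(z)$ whose bad scales in $(0,1]$ are covered by $N(n)$ intervals of the form $[\theta a,a]$.
\end{lem}

\begin{proof}
We find $\delta_k>0$ and $N_k$ by downward induction on $k\le n$, with this property: if $z$ is $(k,\delta_k)$-split at scale $1$, then some $q$ with $d(q,z)\le2(n-k+1)$ has its bad scales in $(0,1]$ covered by $N_k$ such intervals. The lemma follows from the case $k=0$ after rescaling by a constant depending on $n$.

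There are $\epsilon,\tau>0$ with the following property. If $z'$ is $(k,\epsilon)$-split but not $k$-Euclidean at scale $\rho$, then $k<n$, and some $z''\in B_\rho(z')$ is $(k+1,\delta_{k+1})$-split at a scale $\rho'\in[\tau\rho,\rho]$. Indeed, a sequence of counterexamples with $\rho=1$ and $\epsilon,\tau\to0$ subconverges to $\R^k\times Z$, where $Z$ is not a point. By Theorem \ref{known}(1), there is a point near the base point with tangent cone $\R^{k'}$, $k<k'\le n$. This gives a contradiction.

Choose $\delta_k$ by Theorem \ref{known}(2), so that some $z'\in B_1(z)$ is $(k,\epsilon)$-split at all scales $r\le1$. If $z'$ is $k$-Euclidean at all these scales, take $q=z'$. Otherwise choose $\rho\le1$ such that $z'$ is not $k$-Euclidean at scale $\rho$ but is so at all scales in $(2\rho,1]$. Apply the induction hypothesis to $z''$ at scale $\rho'$. We obtain $q$ with $d(q,z')\le(2(n-k)+1)\rho$, whose bad scales below $\rho'$ lie in $N_{k+1}$ intervals. Scales in $[(2n+1)\rho/\eta,1]$ are good for $q$. The remaining ones lie in $[\tau\rho,(2n+1)\rho/\eta]$, which is covered by boundedly many intervals.
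\end{proof}

We return to the sequence $M_i$. Let $z$ lie over a regular point of $X$. There is $\delta(z)\in(0,r_0]$ such that each fixed $r\in(0,\delta(z)]$ is good for $z_i$. By Lemma \ref{cut} and Remark \ref{short}, the subgroup
$$D_z=\langle\,\text{loops at $z$ of length at most }\delta\,\rangle\subset G_z$$
is the same for all $\delta\in(0,\delta(z)]$.

\begin{lem}\label{generators}
Over each regular point $y\in X$ there is a point $q$ with a finitely generated virtually nilpotent subgroup $\Lambda$ such that $\Lambda\subset D_q\subset\cl(\Lambda)$.
\end{lem}

\begin{proof}
Let $y_i\to y$. There are $k$, $\delta\in(0,r_0]$, and $\epsilon_i\to0$ such that $y_i$ is $k$-Euclidean at all scales in $[\epsilon_i,\delta]$. Apply Lemma \ref{bad} at scale $\epsilon_i$ to obtain $q_i\in B_{\epsilon_i}(y_i)$. Among the scales $r_j'=\theta^j\delta$, $j\ge0$, only boundedly many are bad for $q_i$, and these are at most $\epsilon_i/\eta$.

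For each bad $r_j'$, choose a maximal $\theta r_j'$-separated subset of $\{g\in\Gamma(q_i):|g|\le r_j'\}$, for the metric $d(g\tilde q_i,h\tilde q_i)$. By Bishop-Gromov, the total number of chosen elements is bounded. Representing them by shortest loops gives finitely many loops $u_1,\dots,u_l$ at $q$ whose lengths tend to $0$. Let $\Lambda\subset D_q$ be the subgroup they generate.

We claim that each $g\in\Gamma(q_i)$ with $|g|\le r_j'$ is a word in the chosen elements, with all prefixes of norm at most $r_j'/(1-\theta)$. For large $j$, depending on $i$, we have $g=1$. We proceed by downward induction. At a good scale, $g=g'g''$ with $|g'|,|g''|\le r_{j+1}'$. At a bad scale, $g=ug''$ with $u$ chosen and $|g''|\le r_{j+1}'$. In both cases the prefixes have norm at most $r_j'+r_{j+1}'/(1-\theta)=r_j'/(1-\theta)$, as claimed. Since $\delta/(1-\theta)\le1/25$, shortest loops representing the prefixes form a chain with steps among the $u_a$, by Remark \ref{short}. Thus $D_q\subset\cl(\Lambda)$.

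Let $F$ be the free group on $u_1,\dots,u_l$, and fix $\rho\le1$ with $\kappa\rho^2<1$. By Theorem \ref{known}(3), $F$ has a subgroup $F'$ of bounded index whose image in $\pi_1(B_\rho(q_i))$ is nilpotent of step at most $n$. There are finitely many subgroups of bounded index, so we may take $F'$ independent of $i$. Each fixed element of the $(n+1)$-st lower central subgroup of $F'$ is then a $1$-local loop, hence trivial in $G_q$. So $\Lambda$ is virtually nilpotent.
\end{proof}

Next we compare the groups $D_z$ at different points. The use of non-branching below follows the proof of the principal orbit theorem in \cite{GKMS}.

\begin{lem}\label{transport}
For each $w\in X$ there are $\sigma_w\in(0,1)$ and an open dense set $O_w\subset B_{\sigma_w}(w)$ with the following property. Let $z,z'$ lie over regular points of $O_w$. Then every path $t$ from $z$ to $z'$ with $|t|\le10\sigma_w$ satisfies $tD_{z'}t^{-1}=D_z$, and these paths lie in finitely many cosets $tD_{z'}$.
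\end{lem}

\begin{proof}
Let $w_i\to w$, and consider the equivariant limit \cite{FY}
$$(\widetilde U(w_i),\tilde w_i,\Gamma(w_i))\longrightarrow(Y,y,H).$$
By Lemma \ref{complete}, $Y$ is an RCD space. So $Y$ is non-branching and $H$ is a Lie group. Let $F$ be the finite group of components of the stabilizer $H_y$. The compact sets $H(a)=\{h:d(hy,y)\le a\}$ decrease to $H_y$ as $a\to0$. Using a tubular neighborhood of $H_y$, choose $a\le1/100$ and a locally constant extension $\pi:H(a)\to F$ of the quotient map such that:\\
(i) $\pi(gh)=\pi(g)\pi(h)$ whenever $g,h,gh\in H(a)$;\\
(ii) each $h\in\pi^{-1}(1)$ is joined to the identity by a path in $H(1/100)$.\\
Put $b=a/100$ and $B=B_b(y)$. All products to which we apply (i) lie in $H(a)$. For $f\in F$, let $Z_f$ be the closed set of points fixed by some element of $\pi^{-1}(f)$.

\textit{Claim. If $Z_f\cap B$ has an interior point $y_0$, then $B\subset Z_f$.}

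Given $y'\in B$, choose $h\in\pi^{-1}(1)$ minimizing $d(y_0,hy')$. Then $h\in H(4b)$. It suffices to find $k\in H(2b)\cap\pi^{-1}(f)$ fixing $hy'$, since $h^{-1}kh$ then fixes $y'$. This is clear if $hy'=y_0$. Otherwise let $\gamma$ be a minimal geodesic from $y_0$ to $hy'$, and let $y_1\in Z_f\cap B$ be an interior point of $\gamma$. Choose $k_0,k\in\pi^{-1}(f)$ fixing $y_0,y_1$, respectively. Both lie in $H(2b)$. As $ky_0=kk_0^{-1}y_0$ and $\pi(kk_0^{-1})=1$, the choice of $h$ gives $d(ky_0,hy')\ge|\gamma|$. Hence the path that follows $k\gamma$ to $y_1$ and then continues along $\gamma$ is minimal. It shares its last segment with $\gamma$, so $k\gamma=\gamma$ up to $y_1$ by non-branching. Applying non-branching again gives $k\gamma=\gamma$ throughout. This proves the claim.

Let $F_0=\{f:B\subset Z_f\}$. By the claim, $\widetilde O=B\setminus\bigcup_{f\notin F_0}Z_f$ is open and dense in $B$. For $y'\in B$ we have $\pi(H_{y'})\supset F_0$, with equality exactly on $\widetilde O$. The cardinality of $\pi(H_{y'})$ is constant on the intersection of each orbit with $B$. These intersections are the fibers of the limit projection $B\to B_b(w)$, which is open and onto. Thus $\widetilde O$ is the preimage of an open dense set. Put $\sigma_w=b/20$, and let $O_w$ be the part of that set in $B_{\sigma_w}(w)$.

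Now lift $t_i$ to a path from $\tilde z_i$ to $\tilde z_i'$, where $\tilde z_i$ is a lift closest to $\tilde w_i$. The limits $\tilde z,\tilde z'$ lie in $\widetilde O$. By compactness, there is $\delta\le\min\{b,\delta(z')\}$ such that
$$d(g\tilde z',\tilde z')\le\delta\quad\Longrightarrow\quad\pi(g)\in\pi(H_{\tilde z'})=F_0=\pi(H_{\tilde z}).$$
Let $e$ be a loop at $z'$ with $|e|\le\delta$. Its lift from $\tilde z_i'$ ends at $g_i\tilde z_i'$ for some $g_i\in\Gamma(w_i)$, and the lift of $te\bar t$ from $\tilde z_i$ ends at $g_i\tilde z_i$. The limit $g$ of $g_i$ can be written as $hk$ with $k\in H_{\tilde z}$ and $\pi(h)=1$.

By (ii), $\tilde z$ is joined to $g\tilde z=h\tilde z$ by a path in its orbit that stays within $1/50$ of $\tilde z$. Subdivide this path and approximate the division points by orbit points of $\tilde z_i$. This gives a fixed number of deck transformations $1=g_{0,i},\dots,g_{m,i}=g_i$. Each moves $\tilde z_i$ by at most $1/40$, and each $g_{j,i}^{-1}g_{j+1,i}$ moves it by at most $\delta(z)$. By Remark \ref{short}, $te\bar t\in D_z$. So $tD_{z'}t^{-1}\subset D_z$, and equality follows by symmetry.

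Finally, suppose that the lifts of two such paths $t,t'$ have limit end points within $\delta(z')/2$ of each other. Then $\bar tt'$ is homotopic in $U(w_i)$ to a loop of length at most $\delta(z')$, so $t'\in tD_{z'}$. Since $\overline B$ is compact, there are finitely many cosets.
\end{proof}

\begin{proof}[Proof of Proposition \ref{structure}]
Apply Lemma \ref{generators} to a regular point of $O_x\cap B_{\sigma_x/2}(x)$ to obtain $q$ and $\Lambda$. Given $L$, cover $\overline{B_{L+1}(x)}$ by finitely many balls $B_{\sigma_w/2}(w)$, including the one with $w=x$. Let $\lambda$ be the least of the numbers $\sigma_w/10$. Choose a finite $\lambda$-dense set of regular points in $B_{L+1}(x)$ that avoids the nowhere dense sets $B_{\sigma_w}(w)\setminus O_w$. Fix one point over each of them.

Divide a loop at $q$ of length at most $L$ into $m=\lceil L/\lambda\rceil$ arcs of length at most $\lambda$. At each interior division point, insert a round trip to a nearby chosen point. The loop becomes a product of $m$ paths of length at most $5\lambda$. Lemma \ref{transport} applies to each of them; for the first and the last we take $w=x$. It follows that the loop normalizes $D_q$, and that such loops lie in finitely many cosets of $D_q$. Since $\cl(\Lambda)=\cl(D_q)$, the proposition follows.
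\end{proof}

\section{Chains in nilpotent groups}\label{sec_nil}

Let $G=G_q$, let $P$ be a free nilpotent group of finite rank, and let $\Phi:P\to G$ be a homomorphism. We extend $\Phi$ along chains and study the kernel of the extension. Linear filling length for a fixed nilpotent group is known \cite{GHR}; here we need statements that are uniform over its quotients. For Malcev theory we refer to \cite[Chapter 6]{Se}.

Fix a Malcev basis $e_1,\dots,e_h$ of $P$. Thus $P_j=\langle e_j,\dots,e_h\rangle$ satisfies $[P,P_j]\subset P_{j+1}$, and there is a homomorphism $\chi_j:P_j\to\Z$ with kernel $P_{j+1}$ and $\chi_j(e_j)=1$. Put
$$\hat e_j=(e_j,\Phi(e_j)),\qquad E_j=\cl(\{\hat e_j,\dots,\hat e_h\})\subset\sP_j\times G.$$
By Lemma \ref{chains}(1), $E_{h+1}$ is trivial.

\begin{lem}\label{layers}
For each $j$, we have $[E_1,E_j]\subset E_{j+1}$ and $E_j\cap(\sP_{j+1}\times G)=E_{j+1}$.
\end{lem}

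\begin{proof}
We prove the first assertion by downward induction, so we may assume that $E_{j+1}$ is normal in $E_1$. For $g\in E_1$, the centralizer of $g$ in $E_1$ modulo $E_{j+1}$ is closed. Indeed, if a chain $(y_k)$ from $1$ has its steps in this centralizer, then the chain $(y_kgy_k^{-1})$ has its steps in $E_{j+1}$. The centralizer of $\hat e_j$ contains every $\hat e_a$, so it is $E_1$. Hence the centralizer of any $g\in E_1$ contains $\hat e_j$ and $E_{j+1}$, and therefore $E_j$.

For the second assertion, write $\chi=\chi_j$. Let $g\in E_j$ satisfy $\chi(g)=0$. Take a chain $(\sigma(k))_{0\le k\le\nu}$ from $1$ to $g$ with steps in $\{1,\hat e_j^{\pm1},\dots,\hat e_h^{\pm1}\}$. If $\chi\circ\sigma$ vanishes identically, all steps lie in $E_{j+1}$ and we are done. Otherwise let $J>0$ be the maximum of $|\chi\circ\sigma|$, attained at $k_1$. Changing the sign of $\chi$ if necessary, assume $\chi(\sigma(k_1))=J$. Let $k_0$ be the last zero of $\chi\circ\sigma$ before $k_1$, and put $\mu=k_1-k_0$. Define
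$$\beta(l)=\sigma(k_0)^{-1}\sigma(k_0+l),\qquad\beta(-l)=\beta(l)^{-1}\qquad(0\le l\le\mu).$$
Then $\chi(\beta(l))=0$ only for $l=0$.

Consider $f(k,l)=\chi(\sigma(k))-\chi(\beta(l))$ on the integer rectangle $[0,\nu]\times[-\mu,\mu]$. It is nonnegative on the bottom side and nonpositive on the top side. It changes by at most $1$ under horizontal or vertical unit steps. So every path of such steps from bottom to top meets $\{f=0\}$. By planar duality (Steinhaus's chessboard theorem), applied at each index $i$, there is a path in $\{f=0\}$ from the left side to the right side, with diagonal steps allowed. It must begin at $(0,0)$ and end at $(\nu,0)$.

Along this path, $\sigma(k)\beta(l)^{-1}$ is a chain from $1$ to $g$. In the abelian group $E_j/E_{j+1}$, each of its steps is $\hat e_j^m$ with $|m|\le2$. Since $\chi$ vanishes along the chain, $m=0$. As $E_{j+1}$ is closed, $g\in E_{j+1}$.
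\end{proof}

Let $\cB_j\subset\sP$ be the projection of $E_j$, and put $\cB=\cB_1$. By Lemma \ref{layers}, $E_1\cap(1\times G)$ is trivial and $\cB_j=\cB\cap\sP_j$. Thus $E_1$ is the graph of a homomorphism
$$\Phi:\cB\longrightarrow\cl(\Phi(P))$$
that extends the given one. It is onto, because a chain in $G$ with steps $\Phi(e_a)^{\pm1}$ lifts to $\sP\times G$ by recording the internal product of the steps. Let $\cK=\ker\Phi$. On any internal subset of $\cB$, saturation allows us to represent $\Phi$ internally by loops of bounded length. So Lemma \ref{chains}(1) gives:
\begin{center}
$(*)$\quad an internal sequence in $\cB$ that starts at $1$ and has steps in $\cK$ ends in $\cK$.
\end{center}

Let $P_\R$ be the real Malcev completion of $P$. We show that $\cB$ is convex in the following sense.

\begin{lem}\label{convex}
There is a subgroup $W\subset\sP_\R$ with $W\cap\sP=\cB$ that contains $b^\tau$ for all $b\in\cB$ and $\tau\in{}^*[0,1]$.
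\end{lem}

\begin{proof}
Let $V_j$ be the set of finite sums $\sum\tau_a\log b_a$, where $b_a\in\cB_j$ and the $\tau_a\in{}^*\R$ are bounded. By Lemma \ref{chains}(2) and Carath\'eodory's theorem, $V_j$ is an increasing union of a sequence of internal convex sets. Hence any internal average of elements of $V_j$ lies in $V_j$.

By the Baker-Campbell-Hausdorff formula and its inverse, both $[\log a,\log b]$ and $\log(ab)-\log a-\log b$ are fixed rational combinations of logarithms of iterated commutators of $a$ and $b$. Lemma \ref{layers} therefore gives $[V_1,V_j]\subset V_{j+1}$, so $\exp V_j$ is a group. It also shows that $\log:\cB_j\to V_j/V_{j+1}$ is a homomorphism that factors through $\chi=\chi_j$. We extend $\chi$ linearly to the Lie algebra of $P_j$.

Let $b\in\cB_j$ with $J=\chi(b)>0$. Along a chain from $1$ to $b$ as in Lemma \ref{chains}(2), $\chi$ takes every integer value between $0$ and $J$. So we can choose internally $b(m)\in\cB_j$ with $\chi(b(m))=m$ for $0\le m<J$. Define
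$$f(m)=\log b(m)-\frac mJ\log b,$$
regarded as a function on ${}^*\Z/J$. Then $f(m)+f(m')-f(m+m')\in V_{j+1}$ for all $m,m'$. Averaging over $m'$ gives $f(m)\in V_{j+1}$. Hence
$$\log b'\equiv\frac{\chi(b')}J\log b\pmod{V_{j+1}}\qquad\text{for all }b'\in\cB_j\text{ with }|\chi(b')|\le J.$$

Given $v=\sum\tau_a\log b_a\in V_j$, apply this with $b$ the element among the $b_a^{\pm1}$ that maximizes $\chi$. (If the maximum is $0$, then $v\in V_{j+1}$.) We see that $\chi(v)=0$ implies $v\in V_{j+1}$. Also, $|\chi(v)|\le\chi(b^k)$ for some finite $k$. So if $\chi(v)\in{}^*\Z$, then $\chi(v)=\chi(b')$ for some $b'\in\cB_j$.

It follows that each $p\in\sP\cap\exp V_j$ lies in $\cB_j\cdot(\sP\cap\exp V_{j+1})$. By downward induction, $\sP\cap\exp V_j=\cB_j$. Take $W=\exp V_1$.
\end{proof}

The next lemma is an analogue of Steinitz's rearrangement lemma for vectors.

\begin{lem}\label{steinitz}
Let $T\subset\cK$ be internal, and let $N$ be its internal normal closure in $\sP$. Then $N\cap\cB\subset\cK$.
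\end{lem}

\begin{proof}
For an internal normal subgroup $N$, let $N_\R$ be the exponential of the ${}^*\R$-span of $\log N$. This is a normal subgroup of $\sP_\R$. Call $N$ \textit{tame} if $N\cap\cB\subset\cK$ and $N_\R\subset FN$ for some internal set $F\subset W$. The trivial subgroup is tame. We enlarge a tame subgroup $N$ in two ways.

\textit{Step 1. If $\tau\in\cK$ is central modulo $N$, then the internal subgroup $N'$ generated by $N$ and $\tau$ is tame.}

We have $N'_\R=\tau^{{}^*\R}N_\R\subset\tau^{{}^*[0,1]}FN'$. Let $g\in N'\cap\cB$, say $g\in\tau^mN$. We may assume $m>0$. For $0\le l\le m$ we have $g^{-l/m}\tau^l\in N_\R$. So we can choose internally $f_l\in F$ with
$$b_l:=g^{l/m}f_l\in\tau^lN.$$
Then $b_l\in W\cap\sP=\cB$. Replace $b_0$ by $1$ and $b_m$ by $g$. The steps of $(b_l)$ lie in $\tau(N\cap\cB)\subset\cK$, so $g\in\cK$ by $(*)$.

\textit{Step 2. If $T'\subset\cK\cap N_\R$ is internal and central modulo $N$, then the internal subgroup $N'$ generated by $N$ and $T'$ is tame.}

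Here $N'_\R=N_\R\subset FN'$. Let $g\in N'\cap\cB$, and write $g\in\tau_1\cdots\tau_mN$ with $\tau_l^{\pm1}\in T'$. Each prefix lies in $N_\R$, so its coset modulo $N$ has a representative $b_l\in F\cap\sP\subset\cB$. Replace $b_0$ by $1$ and $b_m$ by $g$, and apply $(*)$ as before.

Now let $T_0=T\cup\{1\}$ and $T_{l+1}=\{[\tau,e_a]:\tau\in T_l,\ 1\le a\le h\}$. These are internal subsets of $\cK$, and $T_h=\{1\}$. Let $N^l$ be the internal subgroup generated by $T_l\cup\dots\cup T_h$. By downward induction, $N^{l+1}$ is normal and $T_l$ is central modulo $N^{l+1}$. In particular, $N^0$ is the normal closure of $T$. Suppose that $N^{l+1}$ is tame. Choose at most $h$ elements of $T_l$ whose logarithms span the same space as $\log T_l$. Add them one at a time by Step 1, and add the rest of $T_l$ by Step 2. Thus $N^l$ is tame, and so is $N^0$.
\end{proof}

The last lemma of this section does not involve the sequence. Fix finitely many \textit{variables} and finitely many \textit{function letters}. Let $\cT$ be the free group on the symbols $\psi y$, where $y$ is a variable and $\psi$ is a possibly empty word in the function letters. We call its elements \textit{terms}. The function letters act on $\cT$ as endomorphisms. Assigning elements of $P$ to the variables and endomorphisms of $P$ to the function letters defines a homomorphism $\ev:\cT\to P$.

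\begin{lem}\label{noether}
Every set $\cR$ of terms has a finite subset $\cR_0$ such that $\ev(\cR)\subset\langle\ev(\cR_0)\rangle$ for all assignments.
\end{lem}

\begin{proof}
Let $P$ have rank $r$ and step $\ell$. The Magnus embedding sends its free generators to $1+X_1,\dots,1+X_r$ in the free associative ring over $\Z$, truncated above degree $\ell$. Every endomorphism of $P$ extends to this ring. Describe an assignment by the vector $\xi\in\Z^N$ of all coefficients of the assigned elements and of the images of the generators under the assigned endomorphisms. For each term $w$,
$$\ell!\,\log\ev(w)=f_w(\xi),$$
where $f_w$ is a vector of fixed size whose entries are integer polynomials. By Hilbert's basis theorem, there are $w_1,\dots,w_k\in\cR$ such that $f_w=\sum_jg_{w,j}f_{w_j}$ for all $w\in\cR$, with $g_{w,j}\in\Z[\xi]$. Writing $p_j=\ev(w_j)$, we get
$$\ev(w)=\exp\sum_jg_{w,j}(\xi)\log p_j.$$

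There is an integer $m=m(k,\ell)>0$ such that, for $a\in\Z^k$, the left coset of $\exp\sum a_j\log p_j$ modulo $\langle p_1,\dots,p_k\rangle$ depends only on $a$ modulo $m$. It suffices to check this when the $p_j$ freely generate a free nilpotent group of step $\ell$. In that group, the Malcev coordinates of
$$\exp\Big(-\sum a_j\log p_j\Big)\exp\Big(\sum(a_j+z_j)\log p_j\Big)$$
are rational polynomials in $(a,z)$ that vanish at $z=0$. Take $m$ to be a common denominator of their coefficients.

Each $w\in\cR$ defines a map $(g_{w,j})_j:(\Z/m)^N\to(\Z/m)^k$, and there are finitely many such maps. Let $\cR_0$ consist of $w_1,\dots,w_k$ and one term for each map that occurs.
\end{proof}

\section{Proof of Theorem \ref{one_scale}}\label{sec_proof}

Let $q$ and $\Lambda$ be as in Proposition \ref{structure}, and let $G=G_q$. Conjugating by a minimal geodesic, we may assume that $c_i$ is based at $q_i$, has length at most $4$, and is contractible in $B_3(q_i)$. We must show that $c=1$ in $G$.

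\textit{Step 1. A normal subgroup.} Choose $e\ge1$ such that the subgroup $\Lambda^e$ generated by $e$-th powers is nilpotent. It has finite index in $\Lambda$. Let $\Phi:P\to\Lambda^e$ be a surjection from a free nilpotent group of finite rank. We use the notation of Section \ref{sec_nil}, and put $G'=\cl(\Lambda^e)=\Phi(\cB)$.

Let $(g_k)$ be a chain from $1$ whose steps lie in a finite symmetric generating set of $\Lambda$ containing $1$. Multiply its first $k$ steps internally in the finite group $\Lambda/\Lambda^e$. Let $\rho_k$ represent the result in a fixed transversal containing $1$. Then $(g_k\rho_k^{-1})$ is a chain with steps in $\Lambda^e$. Hence $\cl(\Lambda)=G'\Lambda$.

Since $\Lambda$ normalizes $G'$, the group $\cl(\Lambda)/G'$ is a quotient of $\Lambda/\Lambda^e$. So $G'$ is the closure of the set of all $e$-th powers in $\cl(\Lambda)$. It follows that $G'$ is normal in $G$, and that loops of length at most $L$ lie in finitely many cosets of $G'$.

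\textit{Step 2. A presentation in which $c_i$ is trivial.} Let $A_i$ be the set of loops at $q_i$ of length at most $7$. Let $\Delta_i$ be the group with generators $[a]$, $a\in A_i$, and relations
$$[a][a']=[a'']\quad\text{whenever $aa'$ is $30$-homotopic to $a''$}.$$
We claim that $[c_i]=1$. Finely triangulate a null-homotopy of $c_i$ in $B_3(q_i)$, and replace the images of interior edges by short minimal geodesics. Join $q_i$ to each vertex by a minimal geodesic. Each oriented edge then gives an element of $A_i$, and each triangle gives a relation. So the product of the boundary edges is trivial in $\Delta_i$. This product is $[c_i]$, because each initial arc of $c_i$, closed up by the chosen geodesic, belongs to $A_i$.

\textit{Step 3. Rewriting the relations.} Let $A$ be the internal set given by the $A_i$. Let $t_1,\dots,t_k\in G$ represent the cosets of $G'$ that meet $A$. By saturation, there are internal maps $j:A\to\{1,\dots,k\}$ and $p:A\to\cB$ with
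$$a=t_{j(a)}\Phi(p(a))\quad\text{in }G.$$
As $P$ is free nilpotent and $G'$ is normal, there are internal endomorphisms $\varphi_j^\pm$ of $\sP$ such that
$$\varphi_j^\pm(b)\in\cB,\qquad\Phi(\varphi_j^\pm(b))=t_j^{\pm1}\Phi(b)t_j^{\mp1}$$
for each free generator $b$ of $P$. The same then holds for all $b\in\cB$. Indeed, the pairs $(b,g)$ with $(\varphi_j^\pm(b),t_j^{\pm1}gt_j^{\mp1})\in E_1$ form a closed subgroup containing every $\hat e_a$. In particular, $\varphi_j^\pm(\cK)\subset\cK$.

Let $\mathcal J$ be the finite set of triples $(j(a),j(a'),j(a''))$ arising from the relations of Step 2. We may take it independent of $i$. Those relations hold in $G$. So for each $J=(j,j',j'')\in\mathcal J$ there is $r_J\in\cB$ with $t_jt_{j'}=t_{j''}\Phi(r_J)$. A relation $[a][a']=[a'']$ with triple $J$ then gives an element
$$p(a'')^{-1}\,r_J\,\varphi_{j'}^-(p(a))\,p(a')\in\cK.$$
Let $T$ be the internal set consisting of these elements and $1$.

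\textit{Step 4. A group independent of $i$.} Let $\cT$ be the group of terms whose variables are the free generators of $P$ and the symbols $r_J$, and whose function letters are the $\varphi_j^\pm$. The objects of Step 3 give surjections $\ev_i:\cT\to P$, and together these give $\ev:\cT\to\cB$. Let $\cU$ be generated by $\cT$ and letters $t_1,\dots,t_k$, subject to
$$t_j^{\pm1}wt_j^{\mp1}=\varphi_j^\pm w\quad(w\in\cT),\qquad t_jt_{j'}=t_{j''}r_J\quad(J\in\mathcal J).$$
The image of $\cT$ is normal in $\cU$. Let $\cR$ be the kernel of $\cT\to\cU$. The map $\Phi\circ\ev$ extends to a homomorphism $\cU\to G$, so $\ev(\cR)\subset\cK$.

Let $N_i$ be the normal closure in $P$ of $\ev_i(\cR)$ and of the sets $\psi(T_i)$, where $\psi$ runs over all compositions of the $\varphi_{j,i}^\pm$, including the identity. Since $\cR$ is invariant under the function letters, so is $\ev_i^{-1}(N_i)$. The latter is also normal in $\cT$ and contains $\cR$. Hence its image in $\cU$ is normal, and the quotient $\cU_i$ contains $P/N_i$ as a normal subgroup.

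By the definition of $T_i$, the assignment $[a]\mapsto t_{j(a)}p(a)$ is a homomorphism $\Delta_i\to\cU_i$. Step 2 gives $t_{j(c)}p(c_i)=1$ in $\cU_i$. Now $\cU_i/(P/N_i)$ is the quotient of $\cU$ by the image of $\cT$, which does not depend on $i$. So $t_{j(c)}=w$ in $\cU$ for one fixed term $w$. Put $b=\ev(w)p(c)\in\cB$. Then
$$\Phi(b)=c\ \text{ in }G,\qquad b_i\in N_i.$$

\textit{Step 5. Conclusion.} Add one more variable $y$, and apply Lemma \ref{noether} to the union of $\cR$ and the set of all terms $\psi y$. Evaluate the resulting finite set of terms, letting $y$ range over $T$. This gives an internal set $T'\subset\cK$ such that $N_i$ lies in the normal closure of $T_i'$. By Lemma \ref{steinitz}, $b\in\cK$. Therefore $c=1$ in $G$, which is the desired contradiction.

This proves Theorem \ref{one_scale}, and with it Theorems \ref{local} and A.\qed

\section{Loop spaces}\label{sec_loop}

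Throughout this section, $M$ is closed and simply connected, with $\Ric\ge-(n-1)$ and diameter $d\le D$. By Theorem A, there is $S=C(n,D)d\ge3d$ such that every loop of length at most $3d$ is $S$-homotopic to a constant loop. If $\alpha,\mu$ have the same end points, $|\mu|\le d$, and $|\alpha|\le2d$, then
\begin{center}
$(**)$\quad $\alpha$ and $\mu$ are $(S+d)$-homotopic,
\end{center}
by way of the path $(\alpha\bar\mu)\mu$. That a bound of this kind implies Theorem B is due to Gromov \cite{Gr1} and Nabutovsky-Rotman \cite{NR2}. We include a short proof.

\begin{lem}\label{family}
Let $o\in M$ and let $\gamma:[0,1]\to M$ be continuous. There is a continuous family of paths $\sigma(t)$ from $o$ to $\gamma(t)$, each of length at most $S+2d$. If $\gamma$ is a loop at $o$, we may take $\sigma(0)$ and $\sigma(1)$ constant.
\end{lem}

\begin{proof}
Fix $\epsilon$ less than half the injectivity radius. Subdivide so that $\gamma([t_j,t_{j+1}])\subset B_\epsilon(\gamma(t_j))$, and let $\mu_j$ be a minimal geodesic from $o$ to $\gamma(t_j)$. Let $\alpha_j$ be $\mu_{j+1}$ followed by the short geodesic from $\gamma(t_{j+1})$ to $\gamma(t_j)$. As $t$ runs through $[t_j,t_{j+1}]$, first deform $\mu_j$ to $\alpha_j$ by $(**)$, then retract $\alpha_j$ to $\mu_{j+1}$. The end point stays within $2\epsilon$ of $\gamma(t)$. Append the short geodesic to $\gamma(t)$ to obtain $\sigma(t)$.
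\end{proof}

\begin{proof}[Proof of Theorem B]
Let $z\mapsto\gamma_z$ be the given map on a complex $Z$. By appending short geodesics, the family in Lemma \ref{family} extends continuously to all nearby $z$, with lengths at most $S+3d$. So there is an open cover $O_1,\dots,O_k$ of $Z$, of multiplicity at most $m+1$, with continuous families $\sigma_j(z,t)$ of such paths from $o$ to $\gamma_z(t)$, for $z\in O_j$. Take a subordinate partition of unity $\psi_j$, and put $a_0=0$, $a_j=\psi_1+\dots+\psi_j$. Choose continuous functions $\zeta_j:Z\to[0,1]$, supported in $O_j$ and equal to $1$ on the support of $\psi_j$.

Divide $\gamma_z$ into the arcs $\gamma_z|_{[a_{j-1}(z),a_j(z)]}$. For $z\in O_j$, consider the map
$$[a_{j-1}(z),a_j(z)]\times[1-\zeta_j(z),1]\to M,\qquad(t,\tau)\mapsto\sigma_j(z,t)(\tau).$$
On the side $\tau=1$ it is the $j$-th arc. On the opposite side it is constant, since either $\zeta_j(z)=1$ or $a_{j-1}(z)=a_j(z)$. Push the arc across the rectangle onto the other three sides. This homotopy fixes end points, depends continuously on $z$, and is constant where $\zeta_j=0$. Each new arc has length at most $2(S+3d)$, and for each $z$ at most $m+1$ of them are non-constant. The new curves thus have length at most $2(m+1)(S+3d)$.
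\end{proof}

The \textit{width} of a homotopy is the supremum of the lengths of the trajectories of points. The next corollary extends the width bound of Wu and Zhu \cite{WZ} to all dimensions, without their upper Ricci bound or lower volume bound.

\begin{cor}
Every loop $c$ in $M$ satisfies $\FL(c)\le|c|+C(n,D)d$, and it has a null-homotopy of width at most $C(n,D)d$.
\end{cor}

\begin{proof}
While $|c|>3d$, use $(**)$ to replace its initial arc of length $2d$ by a minimal geodesic. Each replacement shortens the loop by at least $d$. This proves the first assertion. For the second, use the homotopy $(t,\tau)\mapsto\sigma(t)(\tau)$ from Lemma \ref{family}.
\end{proof}

Theorem B also makes the Gromov-Paternain entropy estimate \cite[Chapter 5]{Pa} uniform.

\begin{cor}
For any field $\mathbb F$, the topological entropy of the geodesic flow of $M$ satisfies
$$d\cdot h_{\mathrm{top}}\ \ge\ \frac1{C(n,D)}\,\limsup_{m\to\infty}\frac1m\log\sum_{j\le m}\dim H_j(\Omega M;\mathbb F).$$
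\end{cor}

\begin{proof}
Let $n_T(p,q)$ count the geodesics from $p$ to $q$ of length at most $T$. By Theorem B and the Morse inequalities, the displayed sum is at most $n_T(p,q)$ for $T=C(n,D)(m+1)d$, whenever $p$ and $q$ are not conjugate. Integrate over $q$, and use the inequality $\limsup_{T\to\infty}\frac1T\log\int_Mn_T(p,q)\,dq\le h_{\mathrm{top}}$ from \cite[Chapter 3]{Pa}.
\end{proof}

\begin{rem}\label{area}
Theorem A has no analogue for area. Let $M_k$ be the quotient of the product $S^3\times S^3$ of unit spheres by the circle $\{z^2w^{2k+1}=1\}$ in the torus of Hopf rotations. It is simply connected, with $\sec\ge0$ and diameter at most $2\pi$. It is a circle bundle over $S^2\times S^2$ with Euler class $(2,2k+1)$ and fibers of length at most $2\pi$. A disk bounded by a fiber projects to a sphere of bidegree $(a,b)$ with $2a+(2k+1)b=\pm1$. Hence $|a|\ge k$, and the disk has area at least $\pi k$.

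Nor can the diameter be omitted from Theorem A. A short loop around the middle of a long thin convex surface can be contracted only by stretching it to one of the ends.
\end{rem}

\end{document}
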